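\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Rational curves on smoothings of reducible Calabi--Yau varieties}
\author{Claude}
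\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Calabi--Yau manifold of any dimension $n\geq 3$, obtained by smoothing two Fano manifolds glued along an anticanonical divisor. We show that if the two anticanonical bundles are very ample, then $X$ has a uniruled subvariety of codimension two. No fibration is needed, and $X$ may have Picard number one. The same holds for all Tyurin degenerations with sufficiently positive $T^1$. Under two further conditions we show that rational curves are Zariski dense in the very general deformation of $X$.
\end{abstract}

\subjclass[2020]{Primary: 14J32; Secondary: 14D06, 14J45.}
\keywords{Calabi--Yau manifold, rational curve, Tyurin degeneration, Fano manifold, correspondence.}
\maketitle

\section*{Introduction}

A projective manifold with trivial canonical bundle is expected to contain a rational curve unless it is an \'etale quotient of an abelian variety. For surfaces this is the theorem of Bogomolov and Mumford \cite{MM83}. In higher dimension entire curves are now known to exist \cite{OAI26}, but the problem of rational curves remains open. The classical approach looks for a divisor on the boundary of the nef cone, and then for curves contracted by the associated morphism. It was developed for threefolds in \cite{Wil89,Pet91,HBW92,DF14}, and for fibered varieties of any dimension by Diverio, Fontanari and Martinelli \cite{DFM16} and by Anella \cite{Ane18}. It gives nothing when the Picard number is one. In that case rational curves have typically been found from explicit equations, as Clemens did for the quintic \cite{Cle83}.

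Here we replace the fibration by a degeneration. Let $V=Y_1\cup_Z Y_2$ be a union of two quasi-Fano manifolds along a common anticanonical divisor, as considered by Tyurin \cite{Tyu04}, and put $T^1=N_{Z/Y_1}\otimes N_{Z/Y_2}$. If $|T^1|$ has a smooth member, then $V$ can be smoothed to a Calabi--Yau manifold by the theorem of Kawamata and Namikawa \cite{KN94}. Precise definitions are in Section \ref{defs}. Our main result is the following.

\begin{theorem}\label{main}
Let $V=Y_1\cup_Z Y_2$ be a Tyurin variety of dimension $n\geq3$ such that $T^1$ is the tensor product of two very ample line bundles. Let $X$ be a smoothing of $V$. Then the general member of the family of $X$ contains an immersed rational curve with normal bundle $\Oh^{\oplus(n-3)}\oplus\Oh(-1)^{\oplus2}$. Every smooth member, in particular $X$, has a uniruled subvariety of codimension two.
\end{theorem}

The basic case is that of Fano components. It uses neither equations nor a classification, and it reaches Picard number one.

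\begin{theorem}\label{fano}
Let $Y_1,Y_2$ be Fano manifolds of dimension $n\geq3$ with very ample anticanonical bundles, glued along a smooth anticanonical divisor to a projective variety $V$. Then every smoothing $X$ of $V$ has a uniruled subvariety of codimension two. If $Y_1$ and $Y_2$ have Picard number one, so does $X$.
\end{theorem}

Lang's conjectures \cite{Lan86} predict that rational curves and images of abelian varieties are Zariski dense in a Calabi--Yau manifold. Section \ref{density} is devoted to this question. We call a manifold \emph{conic-fibered} if it has an almost holomorphic map with general fiber $\PP^1$. In dimension at least two this is impossible for Picard number one.

\begin{theorem}\label{dense}
In the setting of Theorem \ref{main} write $T^1=A\otimes B$ with $A$ and $B$ very ample. Suppose that $Y_1$ is not conic-fibered and that, in the embedding given by $B$, every line through a general point of $Z$ contains at most two points of $Z$. Then immersed rational curves with normal bundle $\Oh^{\oplus(n-3)}\oplus\Oh(-1)^{\oplus2}$ are Zariski dense in the very general member of the family of $X$.
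\end{theorem}

The condition on $B$ holds if $B$ is itself a product of two very ample bundles, or if $Z$ is cut out by quadrics.

We build our curves from rational curves in $Y_1$ and $Y_2$ that meet $Z$ in only two points. A chain of such curves has two loose ends. It deforms to $X$ if both ends lie, in general position, on the divisor in $|T^1|$ that defines the smoothing. The difficulty is that the self-correspondences of $Z$ defined by the links might cancel, and so force the ends into special position. We use the factor $A$ to construct links whose correspondence varies continuously. Since correspondences of finite order turn out to be rigid, these links cannot cancel. The factor $B$ is then used to close the chain.

Several ingredients come from earlier work. Correspondences defined by curves meeting an anticanonical divisor in two points are Voisin's $K$-correspondences \cite{Voi04}. Chains in a union of two surfaces are the basis of Chen's construction of rational curves on K3 surfaces \cite{Che99,CGL19}, and Zahariuc studied rational curves on certain reducible Calabi--Yau threefolds \cite{Zah18}. The lifting of chains follows Nishinou and Siebert \cite{NS06}. We do not settle the general conjecture: our proof needs both the degeneration and the positivity of $T^1$.

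\section{Tyurin degenerations}

\subsection{Definitions and notations}\label{defs}
We work over $\C$. Throughout, $n\geq3$ and $m=n-1$.

\begin{definition}
A \emph{quasi-Fano pair} $(Y,Z)$ consists of a projective $n$-dimensional manifold $Y$ with $H^j(Y,\Oh_Y)=0$ for $j>0$, and a smooth divisor $Z\in|-K_Y|$.
\end{definition}

Then $Z$ is connected, $K_Z$ is trivial, and $H^j(Z,\Oh_Z)=0$ for $0<j<m$. In particular $Z$ is not uniruled and $H^0(Z,\Omega_Z^{m-1})=0$. We fix a nonzero holomorphic $m$-form $\Omega$ on $Z$.

If $\Gamma$ is an effective divisor on $Z$, we write $Y_\Gamma$ for the blow-up of $Y$ along $\Gamma$. We identify $Z$ with its strict transform, whose normal bundle is $N_{Z/Y}(-\Gamma)$. If $\Gamma$ is smooth, $(Y_\Gamma,Z)$ is again a quasi-Fano pair.

\begin{definition}
A \emph{Tyurin variety} is a projective normal crossing variety $V=Y_1\cup_ZY_2$ obtained by gluing two quasi-Fano pairs along $Z$. We set $T^1=N_{Z/Y_1}\otimes N_{Z/Y_2}$, and for $\Gamma\in|T^1|$ we put
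$$V_\Gamma=Y_{1,\Gamma}\cup_ZY_2 .$$
We denote by $V_\Gamma^\circ$ the complement of the fibers over the singular points of $\Gamma$.
\end{definition}

The $V_\Gamma$ form a flat family over $|T^1|$. They are projective: if $H$ is ample on $V$ and $k\gg0$, the divisors $kH+Z$ on $Y_{1,\Gamma}$ and $kH-Z$ on $Y_2$ glue to an ample bundle. An equation of $\Gamma$ trivializes the product of the two normal bundles of $Z$ in $V_\Gamma$. So $V_\Gamma^\circ$ is $d$-semistable and is log smooth over the standard log point, compatibly with variations of $\Gamma$ \cite{KN94,Kat96}. Its logarithmic tangent bundle $T^{\log}$ restricts to $T(-\log Z)$ on each component. Along $Z$ the two restrictions are identified compatibly with their projections onto $T_Z$.

\begin{definition}
A \emph{smoothing} of $V$ is a smooth fiber $X$ of a flat projective family over a disc, with smooth total space and central fiber $V_\Gamma$, for some smooth $\Gamma\in|T^1|$. Embedded by a high power of the polarization, $X$ is a smooth point of the Hilbert scheme. The irreducible component $\sH$ through it is the \emph{family of $X$}.
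\end{definition}

Smoothings exist for every smooth $\Gamma$ by \cite[Theorem 4.2]{KN94}. They have $K_X\sim0$, and $H^j(\Oh)=0$ for $0<j<n$ on both $V_\Gamma$ and $X$. Hence $\sH$ contains all small deformations of $X$.

\begin{definition}
A \emph{correspondence} is a closed subset of $Z\times Z$ whose irreducible components have dimension $m$ and dominate both factors. An irreducible correspondence has \emph{multiplier} $\lambda$ if $p_2^*\Omega=\lambda\, p_1^*\Omega$ on it. A correspondence has \emph{finite order} if, together with its transpose, it generates a finite orbit through a very general point of $Z$.
\end{definition}

Correspondences are composed over general points. The composite of two correspondences has finitely many irreducible components.

\subsection{Correspondences of finite order}

\begin{lemma}\label{rigid}
There are only countably many irreducible correspondences of finite order with multiplier $\pm1$.
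\end{lemma}

\begin{proof}
Each of them lies in a correspondence $E$ that is generically an equivalence relation and whose components have multipliers $\pm1$. These conditions on $E$ are constructible in the Chow variety. So if the statement fails, there is a nonconstant algebraic family $E_s$ of such relations over a smooth curve $S$.

Near a general point $(x,s)\in Z\times S$ let $x_1=x,x_2,\dots,x_r$ be the points equivalent to $x$, as holomorphic functions of $(x,s)$. Let $\epsilon_j=\pm1$ be their multipliers. The form $\sum_j\epsilon_jx_j^*\Omega$ is the trace of a holomorphic form under a proper generically finite map, so it extends holomorphically to $Z\times S$. It equals $r\Omega+ds\wedge\xi_s$ with $\xi_s\in H^0(Z,\Omega^{m-1}_Z)=0$. Thus
$$\sum_j\epsilon_j\,x_j^*\Omega=r\,\Omega$$
as forms on $Z\times S$. Pull this identity back by $(x,s)\mapsto(x_i(x,s),s)$. Since $E_s$ is an equivalence relation, the left side is only multiplied by $\epsilon_i$. Therefore $x_i^*\Omega=\epsilon_i\Omega$. Contracting with $\partial/\partial s$ gives $\partial x_i/\partial s=0$ for all $i$, a contradiction.
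\end{proof}

Embed $Z$ in $\PP^N$ by a very ample bundle. We write $\langle x,x'\rangle$ for the line through two distinct points, and use the same letter for a hyperplane and for its equation. An irreducible correspondence $\Psi$ other than the diagonal is \emph{central} if the lines $\langle x,x'\rangle$, for $(x,x')\in\Psi$, all pass through one point.

\begin{lemma}\label{secant}
Let $\Psi$ be an irreducible correspondence other than the diagonal.
\begin{enumerate}
\item If $\Psi$ is central, it has finite order.
\item Suppose $\Psi$ is not central. Let $(x,x')\in\Psi$ be general, let $\psi\colon(Z,x)\to(Z,x')$ be the germ defined by $\Psi$, and let $h$ be a general hyperplane through $x$ and $x'$. Then $dh$ and $\psi^*dh$ are linearly independent in $T_x^*Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z$ is not covered by lines, its projection from any point is generically finite. This proves (1).

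For (2), lift $x$ and $x'=\psi(x)$ locally to holomorphic maps to $\C^{N+1}$, and let $L$ be the plane they span. Consider the linear maps $\alpha,\beta\colon L^\perp\to T_x^*Z$ given by $\alpha(h)=h(dx)$ and $\beta(h)=h(dx')$. Both have rank at least $m-1\geq1$. If (2) fails, then $\alpha(h)\wedge\beta(h)=0$ for all $h$. So either the images of $\alpha$ and $\beta$ lie in a common line, or $\beta=\lambda\alpha$ for a function $\lambda$.

In the first case some nonzero local vector field $v$ satisfies $dx(v),dx'(v)\in L$. Then $L$ is constant along the integral curves of $v$, and $Z$ is covered by lines, which is impossible. In the second case $p=x'-\lambda x$ satisfies $dp\in L$. If the point $[p]\in\PP^N$ is not constant, it describes a curve with tangent line $\PP(L)$. Then $L$ is constant on the positive-dimensional fibers of $[p]$, and again $Z$ is covered by lines. Hence $[p]$ is constant and $\Psi$ is central.
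\end{proof}

\subsection{Bridges}
Let $(Y,Z)$ be a quasi-Fano pair. The bundle $T_Y(-\log Z)$ has trivial determinant. The scheme of morphisms $f\colon\PP^1\to Y$ with $f^*Z=a[0]+b[\infty]$ has tangent space $H^0(f^*T_Y(-\log Z))$ and obstructions in $H^1(f^*T_Y(-\log Z))$; see \cite[Section 5]{KM99}. If an irreducible family of such maps dominates $Y$, then for its general member $f^*T_Y(-\log Z)$ is generically generated by sections. Having degree zero, this bundle is trivial.

\begin{definition}
A \emph{bridge of type $(a,b)$}, with $a,b\geq1$, is a morphism $f\colon\PP^1\to Y$ such that $f^*Z=a[0]+b[\infty]$ and $f^*T_Y(-\log Z)$ is trivial. Its \emph{ends} are $f(0)$ and $f(\infty)$.
\end{definition}

Bridges of a given type form a smooth $n$-dimensional scheme with countably many components, and $f\mapsto f(1)$ is an \'etale map to $Y$. The two end maps to $Z$ are smooth, and their fibers are unions of orbits for the reparametrization action of $\C^*$. In particular a general bridge misses any given closed subset of codimension two in $Y$.

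Moving a bridge $f$ thus defines a germ of biholomorphism
$$\psi_f\colon(Z,f(0))\longrightarrow(Z,f(\infty)).$$
The Zariski closure of its graph is the \emph{correspondence of $f$}. The vector field $t\partial_t$ on $\PP^1$ gives a nowhere vanishing section of $f^*T_Y(-\log Z)$. If $z$ is a local equation of $Z$, its values at $0$ and $\infty$ are $az\partial_z$ and $-bz\partial_z$. The quotient bundle $N_f$ is trivial, and the induced isomorphism between its fibers $T_{f(0)}Z$ and $T_{f(\infty)}Z$ is $d\psi_f$. The logarithmic volume form with residue $\Omega$ is constant on any frame of global sections, so
\begin{equation}\label{mult}
\psi_f^*\Omega=-\frac ab\,\Omega .
\end{equation}
The \emph{cover} $f(t^k)$ is a bridge of type $(ka,kb)$ with the same germ. The \emph{reverse} $f(1/t)$ is a bridge of type $(b,a)$ with the inverse germ.

\begin{lemma}\label{exist}
There is a bridge of type $(1,e)$ in $Y$, for some $e\geq1$, that is birational onto its image.
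\end{lemma}

\begin{proof}
By \cite{MM86}, $Y$ is uniruled. Fix a very general point $y\in Y$. Every rational curve through $y$ is free. Moreover, every $f$ through $y$ with $f^{-1}(Z)\subset\{0,\infty\}$ has $f^*T_Y(-\log Z)$ trivial. Consequently $f^{-1}(Z)$ cannot be a single point, since $T_{\PP^1}(-\log 0)=\Oh(1)$ has no nonzero map to a trivial bundle.

Let $M$ be a component of the normalized space of rational curves through $y$ of minimal degree for an ample divisor. It is proper of dimension $d-2$, where $d$ is the anticanonical degree of its members. It carries a $\PP^1$-bundle $U\to M$, with an evaluation map to $Y$ that contracts a section $\sigma$ to $y$ \cite[II.2, II.3]{Kol96}.

The pullback of $Z$ to $U$ is a divisor of relative degree $d$ disjoint from $\sigma$. Taking its fiberwise barycenter as origin, we identify $U\setminus\sigma$ with a line bundle $\mathcal L$ on $M$. The divisor then has equation
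$$t^d+c_2t^{d-2}+\dots+c_d=0,\qquad c_j\in H^0(M,\mathcal L^{\otimes j}).$$
By the first paragraph the $c_j$ have no common zero, so they define a morphism $c\colon M\to\PP(2,\dots,d)$. On a curve contracted by $c$ the bundle $\mathcal L$ would have degree zero, and then $\sigma^2=0$ on the ruled surface over that curve. But the evaluation map of this surface is generically finite and contracts $\sigma$, so $\sigma^2<0$ by the Hodge index theorem.

Hence $c$ is finite, and by dimension it is surjective. Some member of $M$ therefore meets $Z$ in two points with multiplicities $1$ and $d-1$. It passes through $y$, so it is a bridge.
\end{proof}

Let $\sA$ be the component of the space of bridges containing the one just found.

\begin{lemma}\label{pairs}
Suppose that $e\geq2$ or that $Y$ is not conic-fibered. Then the variety $\{(f,f')\in\sA\times\sA: f(1)=f'(1)\}$ has a component $P$ at whose general point the two curves have different tangent directions at $f(1)$.
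\end{lemma}

\begin{proof}
Every component is \'etale over $Y$ and carries two foliations, whose leaves map to the curves $f$ and $f'$. If the two foliations agree on every component, all members of $\sA$ through a general point have the same image. These images are then the general fibers of a rational map from $Y$ to its Chow variety. A general bridge misses the indeterminacy locus, so this map is almost holomorphic and its general fiber is a $\PP^1$ of anticanonical degree two. Thus $Y$ is conic-fibered and $e=1$.
\end{proof}

The ends of $f$ are submersions from $P$ to $Z$ whose fibers are the leaves of the first foliation. The same holds for $f'$ and the second foliation. We will use the following observation several times.

\begin{remark}\label{noline}
Move a general point of $P$ along the first foliation. The ends of $f$ stay fixed, while each end of $f'$ describes a curve in $Z$. This curve is not a line, because $Z$ is not uniruled. So it lies in no fixed line, and its tangent lines do not all pass through a fixed point. This remains true after composing the end with a local biholomorphism of $Z$, and with the roles of $f$ and $f'$ exchanged.
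\end{remark}

The next proposition produces bridges whose correspondence moves.

\begin{proposition}\label{move}
In the situation of Lemma \ref{pairs}, let $A$ be very ample on $Z$, let $(f,f')\in P$ be general, and let $\sZ$ be a countable set of correspondences. Then there are a smooth divisor $\Delta\in|A|$ and a bridge $\gamma$ of type $(e,e)$ in $Y_\Delta$ whose correspondence is not in $\sZ$.

Moreover, we can take the ends of $\gamma$ arbitrarily close to $f(\infty)$ and $f'(\infty)$, and arrange that $\gamma$ meets the exceptional divisor only over two points, arbitrarily close to $f(0)$ and $f'(0)$.
\end{proposition}

\begin{proof}
Embed $Z$ by $A$. Write $u=f(0)$, $u'=f'(0)$ and $y=f(1)$, and identify $P$ locally with $Y$ near $y$.

\emph{Step 1: the choice of $\Delta$.} By \eqref{mult} the correspondence of a bridge is not the diagonal, so $f(\infty)\neq u$ and $f'(\infty)\neq u'$. By Remark \ref{noline} we have $u\neq u'$, and the line $\langle u,u'\rangle$ contains neither $f(\infty)$ nor $f'(\infty)$. By the same remark it is not tangent to the curve described by $u'$ along the first foliation, nor to the curve described by $u$ along the second.

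Let $h$ be a general hyperplane through $u$ and $u'$. It misses $f(\infty)$ and $f'(\infty)$. The germs $S_1=\{h(u)=0\}$ and $S_2=\{h(u')=0\}$ are smooth hypersurfaces at $y$. The first is a union of leaves of the first foliation and is transverse to the second foliation, and vice versa. In particular $S_1$ and $S_2$ are transverse. So we may move $h$ and $(f,f')$ slightly and assume that $\Delta=Z\cap h$ is smooth.

\emph{Step 2: smoothing a reducible curve.} The strict transform $\tilde f$ of $f$ in $Y_\Delta$ meets $Z$ only at $\infty$. Near $u$ choose coordinates $z,w,v_1,\dots,v_{n-2}$ on $Y$ such that $Z=\{z=0\}$, $\Delta=\{z=w=0\}$, and $f$ is the $z$-axis. Then $N_f$ is generated by $\partial_w$ and the $\partial_{v_i}$, while in the chart $(z,w/z,v)$ the normal bundle of $\tilde f$ is generated by $z\partial_w$ and the $\partial_{v_i}$. Therefore $\tilde f^*T_{Y_\Delta}(-\log Z)$ has the subbundle $T_{\PP^1}(-\log\infty)=\Oh(1)$, with quotient
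\begin{equation}\label{modif}
\ker\bigl(N_f\longrightarrow T_uZ/T_u\Delta\bigr)\simeq\Oh^{\oplus(n-2)}\oplus\Oh(-1).
\end{equation}
So it has no $H^1$, and the values of its sections at $1$ fill $T_yS_1$. The same holds for $\tilde f'$ and $S_2$.

Glue $\tilde f$ and $\tilde f'$ at $1$. We get a map $F$ from a nodal curve with two marked points $p,p'$, such that $F^*Z=e(p+p')$. Since $T_yS_1+T_yS_2=T_yY$, we have $H^1(F^*T_{Y_\Delta}(-\log Z))=0$. Consider the space of pairs consisting of a smooth $\Delta\in|A|$ and a two-pointed stable map of genus zero to $Y_\Delta$ with this contact condition. At $(\Delta,F)$ it is smooth over the product of $|A|$ with the stack of two-pointed prestable curves. Let $\sM$ be its irreducible component through $(\Delta,F)$, and let $\sM_\Delta$ be the component through $F$ of the fiber over $\Delta$. The general member of $\sM_\Delta$ has irreducible source, and the universal curve over $\sM_\Delta$ is smooth at the node of $F$.

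\emph{Step 3: the general smoothing is a bridge.} Suppose the members of $\sM_\Delta$ sweep out a proper subvariety $S$. The germ of the universal curve at the node is irreducible, so it maps into one analytic branch of $S$ at $y$. Now $\sM_\Delta$ contains the reducible curves given by the points of $S_1\cap S_2$. By Step 1 their first components sweep out $S_1$, and their second components sweep out $S_2$. So this branch contains two different hypersurface germs, which is absurd. Hence $\sM_\Delta$ dominates $Y_\Delta$, and bridges form a dense open subset of $\sM$.

\emph{Step 4: the bridges move.} The space $\sM$ contains reducible curves coming from all points of $P$ near $(f,f')$. The map $(f(\infty),f'(\infty))\colon P\to Z\times Z$ is generically an immersion, because the two foliations are different. So the ends of the members of $\sM$ fill a subset of $Z\times Z$ of dimension at least $n=m+1$. The pair of ends of a very general member therefore lies on no correspondence in $\sZ$. Such members exist arbitrarily close to $(\Delta,F)$.
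\end{proof}

\subsection{Closing and smoothing chains}
Let $V=Y_1\cup_ZY_2$ be a Tyurin variety, and let $\Delta\subset Z$ be a smooth divisor, possibly empty.

\begin{definition}
A \emph{chain} of length $k$ is a sequence of bridges $f_1,\dots,f_k$, lying alternately in $Y_{1,\Delta}$ and $Y_2$ and starting in either, such that $f_j$ has type $(w_{j-1},w_j)$, $f_j(\infty)=f_{j+1}(0)$, and $w_0=w_k=1$. The ends of the $f_j$ are its \emph{vertices}, and the $w_j$ are their \emph{weights}. The first and last vertices are the \emph{ends} of the chain.
\end{definition}

The germ $\psi=\psi_{f_k}\circ\dots\circ\psi_{f_1}$ defines the correspondence of the chain. By \eqref{mult} the first $j$ bridges together have multiplier $(-1)^j/w_j$, and the whole chain has multiplier $(-1)^k$.

\begin{definition}
Let $C$ be a chain of smooth rational curves. A map $g\colon C\to V_\Gamma^\circ$ is a \emph{regular curve} if the following hold.
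\begin{enumerate}
\item The set $g^{-1}(Z)$ consists of the nodes of $C$. The two branches at a node map to different components and have the same order of contact with $Z$.
\item The logarithmic differential $\omega_C^{-1}\to g^*T^{\log}$ vanishes nowhere.
\item Its cokernel $N_g$ has $H^1(C,N_g)=0$, and evaluation of $H^0(C,N_g)$ at some point of $C$ is injective.
\end{enumerate}
\end{definition}

\begin{lemma}\label{close}
Let $\Gamma=\Delta+\Sigma\in|T^1|$. Consider a chain with ends $x,x'$ and germ $\psi$. Suppose that
\begin{enumerate}
\item $x$ and $x'$ are smooth points of $\Sigma\setminus\Delta$, and $d\psi(T_x\Sigma)\neq T_{x'}\Sigma$;
\item no other vertex lies on $\Sigma$, and the chain does not meet the exceptional divisor of $Y_{1,\Delta}$ over $\Delta\cap\Sigma$.
\end{enumerate}
Then $V_\Gamma$ has a regular curve containing the strict transforms of all the bridges of the chain.
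\end{lemma}

\begin{proof}
Away from the fibers over $\Delta\cap\Sigma$, the variety $Y_{1,\Gamma}$ is the blow-up of $Y_{1,\Delta}$ along $\Sigma$. Take the strict transforms of the bridges. At an end of the chain that belongs to a bridge in $Y_{1,\Delta}$, the strict transform no longer meets $Z$. At an end that belongs to a bridge in $Y_2$, attach the exceptional fiber of $Y_{1,\Gamma}$ over that point; it meets $Z$ once, transversally. The resulting map $g\colon C\to V_\Gamma^\circ$ satisfies the first two conditions of the definition.

The bundles $N_{f_j}$ glue to a trivial bundle $N_0$ on the source of the original chain, with fiber $T_xZ$. At an end of the first kind, $N_g$ is obtained from $N_0$ by requiring the value of a section to be tangent to $\Sigma$, as in \eqref{modif}. An exceptional fiber has normal bundle $\Oh^{\oplus(n-2)}\oplus\Oh(-1)$. This has no $H^1$, and evaluation identifies its sections with the tangent space of $\Sigma$. So an end of the second kind has the same effect on cohomology. Hence $H^0(N_g)$ and $H^1(N_g)$ are the kernel and cokernel of
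$$T_xZ\longrightarrow T_xZ/T_x\Sigma\ \oplus\ T_{x'}Z/T_{x'}\Sigma,\qquad v\longmapsto(v,d\psi(v)).$$
This map is surjective by (1). Sections of $N_g$ come from constant sections of $N_0$, so they are determined by their value at a general point of a bridge.
\end{proof}

\begin{lemma}\label{lift}
Let $R$ be a complete Noetherian local ring with algebraically closed residue field of characteristic zero, and let $t$ be in its maximal ideal. Let $\sX\to\Spec R$ be a flat projective deformation of $V_\Gamma$ that is a log smooth deformation along $V_\Gamma^\circ$, with local equation $z_1z_2=t$ along $Z$. Then every regular curve extends, as a logarithmic map, over $R'=R[\tau]/(\tau^k-t)$ for some $k$.
\end{lemma}

\begin{proof}
Let $k$ be a common multiple of the contact orders. At a node of contact order $w$ choose coordinates $\xi,\eta$ on the branches with $g^*z_1=\xi^w$ and $g^*z_2=\eta^w$. Choose a deformation of $C$ over $R'$ in which this node becomes $\xi\eta=\tau^{k/w}$. The formulas $z_1=\xi^w$, $z_2=\eta^w$ are compatible with $z_1z_2=\tau^k$, so they make $g$ a logarithmic map of closed fibers.

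By log smoothness, extensions from one order to the next exist locally, and the obstruction to patching them lies in a sum of copies of $H^1(C,g^*T^{\log})$ \cite[Proposition 3.9]{Kat89}. This group vanishes because $H^1(\omega_C^{-1})=H^1(N_g)=0$. The formal extension is algebraic by Grothendieck's existence theorem.
\end{proof}

We need the logarithmic Bogomolov--Tian--Todorov theorem in the following form \cite{KN94,FP22}: the log smooth deformations of a proper $d$-semistable normal crossing variety with trivial dualizing sheaf have a hull that is a power series ring over $\C[[t]]$.

\begin{proposition}\label{transfer}
Let $X$ be a smoothing of $V$. Suppose that $V_{\Gamma_0}$ has a regular curve for some $\Gamma_0\in|T^1|$, not necessarily smooth. Then the general member of the family $\sH$ of $X$ contains an immersed rational curve with normal bundle $\Oh^{\oplus(n-3)}\oplus\Oh(-1)^{\oplus2}$. If regular curves are Zariski dense in $V_{\Gamma_0}$, such curves are Zariski dense in the very general member of $\sH$.
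\end{proposition}

\begin{proof}
Apply Lemma \ref{lift}, with $t=0$, over the completion of $|T^1|$ at $\Gamma_0$, and put $\tau=0$. By semicontinuity the geometric generic member of the family $\{V_\Gamma\}$ has a regular curve.

Let $V_{\Gamma_1}$ be the central fiber of the degeneration defining $X$, and let $R=\C[[t,s_1,\dots,s_r]]$ be the hull of its log smooth deformations. Since $H^1(\Oh)=H^2(\Oh)=0$, the polarization extends uniquely and we get a projective family $\sX\to\Spec R$. The ring $R$ is a domain, and the given degeneration is formally induced from $\sX$. So the map from $\Spec R$ to the Hilbert scheme lands in $\sH$.

Let $\widehat\Oh$ be the completed local ring of $|T^1|$ at $\Gamma_1$, and let $K$ be an algebraic closure of its fraction field. The family $\{V_\Gamma\}$ over $\widehat\Oh$ is a log smooth deformation with $t=0$, so it is induced by a homomorphism $\C[[s_1,\dots,s_r]]\to\widehat\Oh$. Extend this to $R\to K[[t]]$ by $t\mapsto t$. The pullback of $\sX$ is a semistable family over $K[[t]]$ whose closed fiber is the geometric generic $V_\Gamma$.

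A second application of Lemma \ref{lift} gives an immersed $\PP^1$ in the geometric generic fiber of this family. Its normal bundle $\bigoplus\Oh(a_i)$ has degree $-2$. By semicontinuity it has no $H^1$, and its sections are determined by their value at a point. So all $a_i$ are $0$ or $-1$, which gives the stated type. Such a curve is unobstructed, and therefore extends over an \'etale neighbourhood of the corresponding point of $\sH$.

Suppose now that regular curves are dense. For each large $\delta$, finitely many of them have the property that no nonzero section of the $\delta$-th power of the polarization vanishes on all of them. This property is open, so density passes through each of the two generizations above. For each $\delta$ we then get a dense open subset of $\sH$ on which the same property holds. The curves are dense in every member that lies in all these open subsets.
\end{proof}

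\subsection{Proof of Theorem \ref{main}}
Write $T^1=A\otimes B$ with $A,B$ very ample. By Lemma \ref{exist} we have irreducible families $\sA$ and $\sB$ of bridges in $Y_1$ and $Y_2$, of types $(1,e_1)$ and $(1,e_2)$. When describing a chain, we write $\alpha$ or $\beta$ for a cover of some member of $\sA$ or $\sB$, and $\bar\alpha$ or $\bar\beta$ for the reverse of such a cover. Different occurrences of a letter may stand for different members. A member of $\sA$ with ends outside $\Delta$ is also a bridge in $Y_{1,\Delta}$.

Consider the correspondences of all bridges in $Y_1$ and $Y_2$, together with the irreducible correspondences of finite order with multiplier $\pm1$. Let $\sZ$ be the set of irreducible components of all their composites. It is countable by Lemma \ref{rigid}.

\begin{proof}[Proof of Theorem \ref{main}]
We first find a regular curve on some $V_\Gamma$.

\emph{Step 1: the case $e_1=1$ or $e_2=1$.} A general bridge of type $(1,1)$ is a chain, and its ends $x,x'$ are distinct by \eqref{mult}. Choose $\Sigma_A\in|A|$ general through $x$ and $\Sigma_B\in|B|$ general through $x'$. Their tangent spaces at these points are general hyperplanes, and $m\geq2$. So Lemma \ref{close} applies with $\Delta=\emptyset$ and $\Sigma=\Sigma_A+\Sigma_B$.

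\emph{Step 2: two half chains.} Assume now $e_1,e_2\geq2$, and embed $Z$ by $B$. Let $P$ be given by Lemma \ref{pairs} for $Y_1$, and take $(f,f')\in P$ general. Put $u=f(0)$ and $x_2=f(\infty)$. Since $x_2$ is general in $Z$, we can choose a member of $\sB$ from some point $x_1$ to $x_2$, and a member of $\sA$ from some point $x$ to $x_1$. Define $u',x_2',x_1',x'$ in the same way from $f'$. All these points vary holomorphically with $(f,f')$.

The germs taking $x$ to $x_1$, $x_2$ and $u$ have multipliers $-1/e_1$, $1/(e_1e_2)$ and $-1/e_2$. None of these is $1$, so in general the three points are different from $x$. Along the first foliation of $P$ the points $x,x_1,x_2,u$ are fixed, while $x'$ moves. By Remark \ref{noline} and symmetry we may therefore assume
\begin{equation}\label{off}
x\neq x'\qquad\text{and}\qquad x_1,x_2,u,x_1',x_2',u'\notin\langle x,x'\rangle .
\end{equation}

\emph{Step 3: joining the halves.} Take $\Delta\in|A|$ and $\gamma$ as in Proposition \ref{move}, for the set $\sZ$. Move the four bridges of Step 2 slightly so that they are attached to the ends of $\gamma$. After passing to covers we obtain a chain
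\begin{equation}\label{short}
\alpha\,\beta\,\gamma\,\bar\beta\,\bar\alpha\qquad\text{with weights}\qquad 1,\ e_1,\ e_1e_2,\ e_1e_2,\ e_1,\ 1 .
\end{equation}
Here we have moved $\gamma$ slightly, keeping $\Delta$ fixed, so that all the vertices are general points of $Z$. We call the ends $x,x'$ again. Condition \eqref{off} is open. So the line $\langle x,x'\rangle$ contains no other vertex, and no point of $\Delta$ over which the chain meets the exceptional divisor.

\emph{Step 4: closing the chain.} The correspondence $\Psi$ of the chain has multiplier $-1$. The germ of $\gamma$ is the composite of the germ of the chain with germs of bridges in $Y_1$ and $Y_2$. If $\Psi$ had finite order, the correspondence of $\gamma$ would thus belong to $\sZ$, contrary to its choice. By Lemma \ref{secant}(1), $\Psi$ is not central.

Let $\Sigma\in|B|$ be a general hyperplane section through $x$ and $x'$. Condition (1) of Lemma \ref{close} holds by Lemma \ref{secant}(2), and condition (2) holds by Step 3. Hence $V_{\Delta+\Sigma}$ has a regular curve.

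\emph{Step 5: conclusion.} In both cases Proposition \ref{transfer} gives the first assertion. The deformations of a curve with normal bundle $\Oh^{\oplus(n-3)}\oplus\Oh(-1)^{\oplus2}$ sweep out a subvariety of dimension $n-2$. Specialize these subvarieties along a general curve in $\sH$ through a given smooth member. The limit has pure dimension $n-2$. Each of its points lies on a limit of the rational curves, which is a union of rational curves contained in it. So every component of the limit is uniruled.
\end{proof}

\subsection{Fano components}

\begin{proof}[Proof of Theorem \ref{fano}]
By Kodaira vanishing $V$ is a Tyurin variety. The bundles $N_{Z/Y_i}=-K_{Y_i}|_Z$ are very ample, so Theorem \ref{main} applies.

Suppose that both $Y_i$ have Picard number one. The ample divisor $\Gamma$ is connected, so $H^2(Y_{1,\Gamma})\oplus H^2(Y_2)$ has rank three. Its image in $H^2(Z)$ has rank one because $V$ is projective. Thus $b_2(V_\Gamma)=2$. Since $h^{2,0}(X)=0$, the unipotent monodromy on $H^2(X)$ is trivial. The Clemens--Schmid sequence then shows that $H^2(X,\mathbb Q)$ is the quotient of $H^2(V_\Gamma,\mathbb Q)$ by the class of a component. Hence $b_2(X)=1$.
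\end{proof}

\begin{example}\label{ci}
Let $W$ be a Fano manifold of dimension $n+1$ with $-K_W=A\otimes B$, where $A$ and $B$ are very ample. Take general $Y_1\in|A|$, $Y_2\in|B|$ and $X\in|-K_W|$. The pencil spanned by $Y_1+Y_2$ and $X$ has local equation $z_1z_2=ts$. Blowing up $Y_1$ in its total space exhibits $X$ as a smoothing of $Y_1\cup Y_2$, with $T^1=-K_W|_Z$. Theorem \ref{fano} does not require any such common ambient variety.
\end{example}

\begin{remark}
The theorem of \cite{Ane18} gives a uniruled divisor on a Calabi--Yau variety with a genus one fibration. In our setting one should not expect more than codimension two. The quintic threefold is covered by Example \ref{ci}, and Clemens's conjecture predicts that a very general quintic has only countably many rational curves.
\end{remark}

\section{Zariski density}\label{density}

We keep the notation $\sA,\sB,\sZ$ and assume the hypotheses of Theorem \ref{dense}. We embed $Z$ by $B$. To obtain a dense set of curves we close many long chains with the same divisor $\Sigma\in|B|$.

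\subsection{Preliminary results}
The first lemma applies to every chain of even length with distinct ends.

\begin{lemma}\label{even}
A correspondence with multiplier $1$ is not central.
\end{lemma}

\begin{proof}
Let $\Psi$ be central with center $p$. Let $p_1,p_2\colon\Psi^\nu\to Z$ be the projections from its normalization. The rational map $(x,x')\mapsto\langle x,x'\rangle$ is given by the sections $x_ix'_j-x_jx'_i$ of $p_1^*B\otimes p_2^*B$, whose base locus is $\{p_1=p_2\}$. Since $\langle x,x'\rangle=\langle x,p\rangle$, the same map is given by sections of $p_1^*B$. If the base locus contained no divisor, then $p_2^*B^{-1}$ would be effective, which is absurd.

So there is a prime divisor $F\subset\Psi^\nu$ on which $p_1=p_2$. As $\Psi^\nu\to Z\times Z$ is finite, $F_0=p_1(F)$ is a divisor in $Z$. The projection from $p$ is generically finite on $Z$. Choose a birational model $Z_0$ of its image on which $F_0$ dominates a divisor. Near a general point of $F_0$ the map $Z\dashrightarrow Z_0$ has the form $(w,v)\mapsto(w^r,v)$ in analytic coordinates, with $F_0=\{w=0\}$.

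Near a general point of $F$, both $p_1$ and $p_2$ take values in this chart, and they induce the same map to $Z_0$. Hence $v\circ p_2=v\circ p_1$ and $w\circ p_2=\zeta\, w\circ p_1$ with $\zeta^r=1$. Write $\Omega=g(w,v)\,dw\wedge dv_1\wedge\dots\wedge dv_{m-1}$, with $g$ a unit. Multiplier $1$ means that $\zeta g(\zeta w,v)=g(w,v)$, and setting $w=0$ gives $\zeta=1$. Then $\Psi$ is the diagonal, a contradiction.
\end{proof}

Since $Y_1$ is not conic-fibered, Proposition \ref{move} gives a smooth $\Delta\in|A|$ and an irreducible family $\sG$ of bridges of type $(e_1,e_1)$ in $Y_{1,\Delta}$, whose correspondence is not in $\sZ$. From now on $\gamma$ denotes a cover of a member of $\sG$ or of its reverse.

Let $\Phi$ be the union of the correspondences of all chains of the form \eqref{short}. It is symmetric. By Step 4 of the proof of Theorem \ref{main}, it does not have finite order. These chains begin and end in $Y_{1,\Delta}$. The chains
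\begin{equation}\label{long}
\beta\,\alpha\,\beta\,\gamma\,\bar\beta\,\bar\alpha\,\bar\beta\qquad\text{with weights}\qquad 1,\ e_2,\ e_1e_2,\ e_1e_2^2,\ e_1e_2^2,\ e_1e_2,\ e_2,\ 1
\end{equation}
begin and end in $Y_2$. A \emph{block} is a chain \eqref{short} followed by a chain \eqref{long}. Blocks have even length and can be concatenated. They are parametrized by finitely many irreducible varieties, namely the components of fiber products over $Z$ of copies of $\sA$, $\sB$ and $\sG$. Each of these varieties dominates all its factors.

Fix a countable algebraically closed field $k_0\subset\C$ over which all these data are defined. A complex point of an irreducible variety defined over $k_0$ is \emph{generic} if it lies in no proper closed subset defined over $k_0$. The group $\operatorname{Aut}(\C/k_0)$ is transitive on generic points. If one vertex of a block is generic in $Z$, then all are. So blocks define a locally finite directed graph on the generic points of $Z$, with an edge from the first end of a block to the last.

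\begin{lemma}\label{orbit}
From any generic point one can reach infinitely many points in this graph.
\end{lemma}

\begin{proof}
Let $O(x)$ be the set of points that can be reached from $x$, including $x$. Its cardinality does not depend on $x$. Suppose it is finite. Then $z\in O(x)$ implies $O(z)=O(x)$.

Let $(x,y)$ and $(x',y)$ be in $\Phi$. Choose a chain \eqref{long} from $y$ to some point $z$. There are blocks from $x$ to $z$ and from $x'$ to $z$, so $O(x)=O(z)=O(x')$. Since $\Phi$ is symmetric, the orbit of $x$ under $\Phi$ is contained in the finite set $O(x)\cup\Phi(O(x))$. This is a contradiction.
\end{proof}

\begin{lemma}\label{paths}
There is an irreducible variety $M$ of blocks with the following property. For every $N$ there are a generic $\mu\in M$ and disjoint sets $S,S'$ of $N$ generic points of $Z$ such that any $x\in S$ and $x'\in S'$ are the ends of a chain of even length which contains $\mu$ and has no other vertex equal to $x$ or $x'$.
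\end{lemma}

\begin{proof}
By Lemma \ref{orbit} and local finiteness, for every $L$ there is a shortest directed path $z_{-L},\dots,z_{L+1}$. Let $\mu_j$ be a block from $z_j$ to $z_{j+1}$. After reparametrizing its bridges, we may assume that $\mu_0$ is generic in its variety of blocks. One such variety $M$ occurs for infinitely many $L$.

The distance from $x$ to $x'$ in the graph is invariant under $\operatorname{Aut}(\C/k_0)$. So it is constant, possibly infinite, on the generic points of an irreducible correspondence defined over $k_0$. Only finitely many irreducible correspondences relate the first end of a block to one of its vertices. Let $K\geq1$ bound the finite distances attached to these and to their transposes. Since our path is shortest, $z_i$ can be a vertex of $\mu_j$ only if $|i-j|\leq K$.

For $L\geq K+N$ choose $S\subset\{z_i:i<-K\}$ and $S'\subset\{z_i:i>K\}$. Given $x\in S$ and $x'\in S'$, take the part of the path from $x$ to $x'$. The point $x$ occurs as a vertex only before $\mu_0$, and $x'$ only after it. Discard the bridges before the last occurrence of $x$ and after the first occurrence of $x'$. A discarded portion joins a generic point to itself, so its correspondence is the diagonal and its multiplier is $1$. It therefore has even length, and the cut is made at a vertex of weight one. What remains is the required chain.
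\end{proof}

\subsection{Proof of Theorem \ref{dense}}

\begin{proof}
Let $M$ be as in Lemma \ref{paths}. Call a pair $(\mu,\Sigma)\in M\times|B|$ \emph{good} if $\mu$ is part of a chain that satisfies the hypotheses of Lemma \ref{close} for $\Delta+\Sigma$.

\emph{Step 1: good pairs are Zariski dense.} Take $\mu,S,S'$ as in Lemma \ref{paths}, and let $x\in S$, $x'\in S'$. The correspondence of the chain joining them is not the diagonal, and it is not central by Lemma \ref{even}. The line $\langle x,x'\rangle$ contains no third point of $Z$. In particular it contains no other vertex and no point of $\Delta$. By Lemma \ref{secant}, $(\mu,\Sigma)$ is good for general $\Sigma$ in $x^\perp\cap x'^\perp$, where $x^\perp\subset|B|$ is the hyperplane of divisors through $x$.

Suppose the good pairs are not dense. Their closure is defined over $k_0$. So there is a number $\delta$ such that its fiber over any generic $\mu$ lies in a hypersurface $D\subset|B|$ of degree $\delta$. Take $N>\delta$. For $x\in S$ the $N$ subspaces $x^\perp\cap x'^\perp$ are distinct hyperplanes of $x^\perp$, since no three of our points are collinear. Hence $x^\perp\subset D$. But then $D$ contains $N>\delta$ hyperplanes, which is impossible.

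\emph{Step 2: fixing $\Sigma$.} The pairs consisting of a chain and a divisor $\Sigma$ as in Lemma \ref{close} form countably many irreducible varieties. Each is smooth over $|B|$ by the transversality in condition (1), so each dominates $|B|$. By Step 1 their images are therefore dense in the generic fiber of $M\times|B|\to|B|$.

Fix a projective closure of $M$. For each degree, finitely many of these images have generic fibers whose union lies in no hypersurface section of that degree. The same then holds over a dense open subset of $|B|$. So for very general $\Sigma$, the blocks $\mu$ with $(\mu,\Sigma)$ good are Zariski dense in $M$.

\emph{Step 3: conclusion.} The variety $M$ dominates $\sA$ and $\sB$. So the bridges of these blocks are Zariski dense in both $Y_1$ and $Y_2$. By Lemma \ref{close}, regular curves are Zariski dense in $V_{\Delta+\Sigma}$. Proposition \ref{transfer} completes the proof.
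\end{proof}

If $B$ is a product of two very ample bundles, any three distinct points impose independent conditions on $|B|$. If $Z$ is cut out by quadrics, a line through three of its points lies in $Z$, and so cannot pass through a general point. In both cases the hypothesis on $B$ holds, and we obtain the following statement in Picard number one.

\begin{corollary}
Let $Y_1,Y_2$ be Fano manifolds of dimension $n\geq3$ and Picard number one, glued along a smooth anticanonical divisor $Z$. Suppose that $-K_{Y_i}|_Z=r_iH$ for a very ample divisor $H$ on $Z$, and that either $r_1+r_2\geq3$ or $H$ embeds $Z$ as an intersection of quadrics. Then rational curves are Zariski dense in the very general member of the family of any smoothing of $Y_1\cup_ZY_2$.
\end{corollary}

By Example \ref{ci}, this applies to the very general deformation of a Calabi--Yau complete intersection of dimension at least three in a rational homogeneous variety of Picard number one, provided that some equation is not linear. One splits off a linear factor from an equation of largest degree.

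\end{document}
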